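\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\def\eps{\epsilon}
\def\del{\partial}
\def\vr{\varrho}
\def\vt{\vartheta}
\def\<{\langle}
\def\>{\rangle}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\H{{\mathbb H}}
\def\AA{{\mathcal A}}
\def\BB{{\mathcal B}}
\def\DD{{\mathcal D}}
\def\EE{{\mathcal E}}
\def\FF{{\mathcal F}}
\def\HH{{\mathcal H}}
\def\RR{{\mathcal R}}
\def\VV{{\mathcal V}}
\def\bh{{\mathbf h}}
\def\bJ{{\mathbf J}}
\def\bn{{\mathbf n}}
\def\su{{\mathsf u}}

\begin{document}

\title[Vanishing Viscosity for Weakly Nonlinear Sound]
{Global Weak Solutions of the Khokhlov-Zabolotskaya Equation by Vanishing Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weak sound waves that travel in nearly one direction in the plane obey the Khokhlov-Zabolotskaya equation, a two-dimensional system of conservation laws whose solutions form shocks. We prove that for all periodic $L^2$ data its viscous approximations converge along a subsequence to a global weak solution. For data of finite Hamiltonian the convergence is strong, and solutions decay uniformly in the viscosity. No smallness, symmetry, or a priori bound is assumed. The proof is a compensated compactness argument based on a family of nonlocal convex entropies.
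\end{abstract}

\maketitle

\section{Introduction}

We study the equation
\begin{equation}\label{KZK}
 u_t = u u_x + \AA u + \DD u ,\qquad
 \AA=\del_x^{-1}\del_y^2 ,\qquad \DD=\nu_1\del_x^2+\nu_2\del_y^2 ,
\end{equation}
for functions on the torus $\T^2$ that have mean zero in $x$. It is the weakly nonlinear-dissipative approximation of gas dynamics for sound waves whose directions lie close to the $x$-axis \cite{ZK,Ro2}. Without viscosity it becomes
\begin{equation}\label{KZ}
 u_t = \big(\tfrac12u^2\big)_x + v_y ,\qquad v_x=u_y .
\end{equation}
Up to a reflection this is the Khokhlov-Zabolotskaya equation. It is also called the unsteady transonic small disturbance equation and the dispersionless Kadomtsev-Petviashvili (KP) equation. It plays the role of the Burgers equation for the focusing, diffraction, and reflection of weak shocks \cite{HB}.

Jiang and Levermore \cite{JL} built a global theory for the weakly nonlinear-dissipative approximations of hyperbolic-parabolic systems with entropy. Their equations consist of a skew-adjoint term, a quadratic term that conserves the $L^2$ norm, and a diffusion. Equation \eqref{KZK} is a diffractive counterpart with the same structure. In their theory all compactness comes from strict dissipativity, and it is lost when the viscosity becomes small compared with the amplitude. That is the regime of shock waves. The question is whether the nonlinearity can then supply the compactness.

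In one dimension it can. This is the theory of Tartar \cite{Ta} and DiPerna \cite{Di}, which has also been applied to steady plane flow \cite{Mo}. For small variation one has the theorem of Bianchini and Bressan \cite{BB}. These methods are tied to two independent variables. For the viscous equation with $\nu_2=0$, Rozanova-Pierrat \cite{Ro1} proved global existence for small data, and she proved blow-up for \eqref{KZ}. Wave breaking was analyzed by Manakov and Santini \cite{MS}. Grava, Klein, and Eggers \cite{GKE} studied the viscous limit just after breaking by formal and numerical methods. We know of no earlier proof that viscous limits solve \eqref{KZ} for general data after shocks have formed.

We prove the following, as $\nu_1,\nu_2\to0$ in an arbitrary ratio.
\begin{itemize}
\item For all $L^2$ data, every weak limit of solutions of \eqref{KZK} is a global weak solution of \eqref{KZ}. It satisfies the energy inequality and an infinite family of entropy inequalities (Theorem \ref{T-exist}).
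\item If initially $u\in L^3$ and $v\in L^2$, the convergence is strong in $L^q$ for every $q<2$ (Theorem \ref{T-strong}).
\item For such data the solutions tend to zero as $t\to\infty$, uniformly in the viscosity (Theorem \ref{T-decay}).
\end{itemize}
We do not prove uniqueness, and the method is special to one transverse variable.

The entropies come from the known fact \cite{KG,MS} that \eqref{KZ} is the compatibility condition of
\[
 S_y=\tfrac12S_x^2+u ,\qquad S_t=\tfrac13S_x^3+uS_x+v .
\]
If $S$ is complex then $h=\operatorname{Im}S$ is formally, at each time, a critical point of
\begin{equation}\label{action}
 \int_{\T^2}\Big(\frac{h_y^2}{2h_x}+\frac{h_x^3}{6}-u\,h_x\Big) .
\end{equation}
The negative of the minimum of \eqref{action} is a convex functional of $u$, and we show that \eqref{KZK} dissipates it. Oscillations of $u$ would lower the homogenized integrand of \eqref{action}. By perturbing \eqref{action} we derive two commutation relations for the homogenized quantities. These relations force the homogenized integrand to be the one built from the weak limit of $u$.

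Functionals like \eqref{action} are familiar from first-order mean field games \cite{CG} and matrix models \cite{Ma}. The zero dispersion limit of KP, which is a different limit, is studied through large deviations of nonintersecting paths in \cite{Airy}. We use standard ideas of $\Gamma$-convergence \cite{DM}. The averaging over all slopes in Section 6 is in the spirit of rigidity theorems for tori without conjugate points \cite{BI}.

Section 2 defines the entropies and Section 3 computes their evolution. Section 4 constructs the homogenized quantities. Section 5 derives the commutation relations and Section 6 solves them. Section 7 contains the existence and convergence theorems, and Section 8 applies them to large-time behavior.

\section{A Family of Convex Entropies}

\subsection{Viscous Solutions}
Integrals over tori are normalized to have total mass one. Let $\H$ be the subspace of $L^2(\T^2)$ of real functions with mean zero in $x$. The operator $\AA$ is a skew-adjoint Fourier multiplier on $\H$. For $0<\nu_1,\nu_2\le1$ and smooth data in $\H$, equation \eqref{KZK} therefore has a unique global smooth solution, by the usual energy estimates for the two-dimensional Navier-Stokes system. Its $L^2$ norm is nonincreasing. We call it a {\em viscous solution}.

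\subsection{The Action}
Let $\Xi=(0,\infty)\times\R$. For $p=(\vr,j)\in\Xi$ put
\[
 \alpha=j/\vr ,\qquad P=\tfrac13\vr^3 ,\qquad L(p)=\tfrac12\vr\alpha^2+\tfrac16\vr^3 .
\]
Set $\alpha=L=0$ at $p=0$, and $L=\infty$ off $\Xi\cup\{0\}$. Then $L$ is convex and lower semicontinuous. Given two states, $\Delta$ denotes the first value minus the second. The subscript $+$ marks the state with the larger $\vr$, and $-$ marks the other. We have
\begin{equation}\label{D}
\begin{aligned}
 D(p,p')&:=\tfrac12L(p)+\tfrac12L(p')-L\big(\tfrac12(p+p')\big)\\
 &=\frac{\vr\vr'(\Delta\alpha)^2}{4(\vr+\vr')}+\frac{(\vr+\vr')(\Delta\vr)^2}{16} .
\end{aligned}
\end{equation}
Because $|\Delta j|\le\vr_-|\Delta\alpha|+|\Delta\vr||\alpha_+|$, this gives
\begin{equation}\label{Dbound}
 |\Delta\vr|^3\le16D ,\qquad
 |\Delta p|\le C\big(D^{1/6}+D^{1/2}\big)\big(1+L(p)+L(p')\big)^{1/2} .
\end{equation}
We will also use
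\begin{equation}\label{Pa}
 |\Delta(P\alpha)|\le P_-|\Delta\alpha|+|\Delta P|\,|\alpha_+| .
\end{equation}

For $\xi=(b,m)\in\Xi$ let $l_\xi=bx+my$. Let $\HH_\xi$ be the set of $h$ such that $\tilde h=h-l_\xi\in W^{1,1}(\T^2)$ and the {\em action} $\int L(\nabla h)$ is finite. The action bounds $\nabla h$ in $L^3\times L^{3/2}$.

\begin{Lem}\label{L-equi}
Subsets of $\HH_\xi$ with bounded action are equicontinuous.
\end{Lem}

\noindent{\bf Proof.}
Mollification lowers the action, so we may take $h$ smooth. Write $\nabla h=(\vr,j)$. By the Cauchy-Schwarz inequality, $\int|j|\,dx$ is bounded in $L^2(dy)$. Suppose that $h(x_0+r,y_0)-h(x_0,y_0)\ge\mu$. Test $\vr_y=j_x$ against a cutoff of $[x_0,x_0+r]$ of width $R=r+C\mu^{-1}|y-y_0|^{1/2}$. As long as $R\le1$, we find that $\vr(\cdot,y)$ has mass at least $\mu/2$ on an interval of length $3R$. Hence $\int\vr^3dx\ge c\mu^3R^{-2}$. The integral of this bound over $y$ tends to infinity as $r\to0$. This proves equicontinuity in $x$. Local averages in $x$ are equicontinuous in $y$ by the bound on $j$. \qed

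\medskip
For $w\in L^2(\T^2)$ define the {\em entropy}
\begin{equation}\label{E}
 \EE_\xi(w)=L(\xi)-\min_{h\in\HH_\xi}\int\big(L(\nabla h)-w\,h_x\big) .
\end{equation}
It is convex and continuous in $w$. By \eqref{Dbound} the minimizer is unique up to a constant, and along every minimizing sequence $h_x$ converges in $L^3$ and $h_y$ converges in measure. The actions converge too, so $L(\nabla h)$ converges in $L^1$ by the Fatou Lemma. The identity
\begin{equation}\label{cubic}
 \vr^3-b^3-3b^2(\vr-b)=(\vr-b)^2(\vr+2b)\ge|\vr-b|^3
\end{equation}
shows that
\begin{equation}\label{Ebound}
 0\le\EE_\xi(w)\le C\|w\|_{3/2}^{3/2}\qquad\hbox{for }w\in\H .
\end{equation}

\section{Entropy Inequalities}

In this section $u$ is a fixed viscous solution. We write $X=(t,x,y)$ and $Q=(0,T)\times\T^2$.

\subsection{Perturbed Actions}
Let $h=(h_i)$ have one or two components $h_i\in\HH_{\xi_i}$. Let $z_i(X,\tilde h)$ and $G(X,\tilde h)$ be smooth functions. Write $\del_k$ for the derivative in $\tilde h_k$, and assume
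\begin{equation}\label{hyp}
 c\le z_i\le C ,\quad G\ge c|\tilde h|-C ,\quad
 \del_kz_i\le0\ \ (k\ne i) ,\quad \sum_k\del_kz_i>0 .
\end{equation}
Put $\rho_i=\del_xh_i$ and $p_i=\nabla h_i/z_i$. Let $\vr_i=\rho_i/z_i$, $\alpha_i$, and $P_i$ be the quantities associated with $p_i$. Define
\[
 \FF_t(h)=\int_{\T^2}\Big(\sum_i\big[z_iL(p_i)-u\rho_i\big]+G\Big) ,\qquad
 \Phi(t)=\min\FF_t .
\]
We introduce two space-time vectors, with components in the order $(t,x,y)$:
\begin{gather*}
 \bh_i=(H_i,\rho_i,\rho_i\alpha_i) ,\qquad
 H_i=\rho_i\big(\alpha_i^2-\tfrac13\vr_i^2+u\big) ,\\
 \bJ_i=P_i\big(1,\ \alpha_i^2+\tfrac15\vr_i^2-u,\ -2\alpha_i\big) .
\end{gather*}
Their products do not involve $u$:
\[
 \bJ_k\cdot\bh_i=z_i\vr_iP_k\big[(\alpha_k-\alpha_i)^2+\tfrac15\vr_k^2-\tfrac13\vr_i^2\big] .
\]
Consequently, locally uniformly in $b>0$ and $A\in\R$,
\begin{equation}\label{self}
\begin{aligned}
 -\bJ\cdot\big(\bh-(0,b,bA)\big)
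 &=\tfrac25zP^2+bP\big[(\alpha-A)^2-A^2+\tfrac15\vr^2-u\big]\\
 &\ge c|\bJ|-C(1+u^2) .
\end{aligned}
\end{equation}
Moreover $(\bJ_k-\bJ_i)\cdot\bh_i\ge0$. Adding the two such terms gives
\begin{equation}\label{cross}
\begin{gathered}
 -\Delta\bJ\cdot\Delta\bh\ge\min(z_0,z_1)\big[\Gamma+\vr_+P_-(\Delta\alpha)^2\big] ,\\
 \Gamma=\tfrac25(\Delta P)^2+\tfrac1{15}\vr_0\vr_1(\vr_0^2-\vr_1^2)^2 .
\end{gathered}
\end{equation}
Finally, set
\begin{align*}
 \RR&=\int_{\T^2}\Big(G_t+\sum_k\del_kG\,H_k
   -\sum_i\bJ_i\cdot\Big[\nabla_Xz_i+\sum_k\del_kz_i\,\big(\bh_k-(0,\xi_k)\big)\Big]\Big) ,\\
 \VV&=\int_{\T^2}\Big(\DD G+\tfrac16\sum_i\rho_i^3\,\DD(z_i^{-2})\Big) .
\end{align*}
In these two formulas the derivatives in $X$ are taken at fixed $\tilde h$. Neither formula contains a derivative of $u$.

\begin{Lem}\label{L-master}
For every $\eps_0>0$ there is a measurable family $h(t)$, with bounded $\rho_i$, such that $\FF_t(h(t))\le\Phi(t)+\eps_0$ on $[0,T]$ and
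\begin{equation}\label{master}
 \int_{t_1}^{t_2}(\RR-\VV)\,dt\le\Phi(t_2)-\Phi(t_1)+\eps_0
 \qquad\hbox{for }0\le t_1\le t_2\le T .
\end{equation}
\end{Lem}

\noindent{\bf Proof.}
{\em Step 1: Regularization.}
Let $\beta(\rho)=1/\rho+1/(R-\rho)$ on $(0,R)$, and $\beta=\infty$ elsewhere. Let $h(t)$ be a measurably chosen minimizer of $\FF^\eps_t=\FF_t+\eps\sum_i\int\beta(\rho_i)$, and let $\Phi^{\eps,R}$ be the minimum. Let $\Phi^{0,R}$ be the minimum of $\FF_t$ subject to $\rho_i\le R$. Convex combination with $l_{\xi_i}$ shows that $\Phi^{\eps,R}\downarrow\Phi^{0,R}$ as $\eps\to0$. Mollification shows that $\Phi^{0,R}\downarrow\Phi$ as $R\to\infty$. Both limits are uniform in $t$ by the Dini Theorem. In particular
\begin{equation}\label{barrier}
 \eps\int\beta(\rho_i)\le\Phi^{\eps,R}-\Phi^{0,R}\to0\qquad\hbox{as }\eps\to0 .
\end{equation}
By Lemma \ref{L-equi}, $\tilde h$ is bounded uniformly in $t$, $\eps\le1$, and large $R$.

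{\em Step 2: Regularity.}
We compare with translates, as is done for mean field games in \cite{GM}. Let $h^e$ be obtained by translating $\tilde h$ by $e\in\R^2$. Moving the translation onto the coefficients shows that $\FF_t^\eps(h^e)$ is smooth in $e$. It is minimal at $e=0$. Therefore $\FF^\eps_t(h^e)\le\Phi^{\eps,R}+C|e|^2$, and the second derivatives at $e=0$ yield
\begin{equation}\label{visc}
 \sum_i\int\rho_i\,\DD u\le\VV .
\end{equation}

Now use $\frac12(h+h^e)$ as a competitor. Since $\rho_i\le R$, we have $\nabla h\in L^2$ and $\|h^e-h\|_2\le C|e|$. The dependence of $z_i$ and $G$ on $\tilde h$ thus costs at most $C|e|^2+C|e|\,\|\rho^e-\rho\|_2$. The last term is absorbed by the uniform convexity of $\beta$. For each component we obtain
\[
 \int\frac{\rho\rho^e}{\rho+\rho^e}(\Delta\alpha)^2
 +\big(\Delta\rho^{-1/2}\big)^2+\big(\Delta(R-\rho)^{-1/2}\big)^2\le C_{\eps,R}|e|^2 .
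\]
Thus $\rho^{-1/2}$ and $(R-\rho)^{-1/2}$ lie in $H^1$. By the Sobolev and H\"older inequalities, $\rho^{\pm1}$, $(R-\rho)^{-1}$, and $\alpha$ lie in the algebra $\bigcap_{s<2}W^{1,s}$. This justifies the calculations below.

The Euler-Lagrange expression $Y_i$ of $\FF^\eps_t$ is now integrable. Convex variations give $\int Y_i(k-h_i)\ge0$ for smooth $k\in\HH_{\xi_i}$ with $0<k_x<R$. By approximation this holds whenever $k-l_{\xi_i}$ is bounded and periodic and $0\le k_x\le R$. For almost every $y$ the continuous function $\rho_i(\cdot,y)$ stays away from $0$ and $R$. We may therefore vary $h_i$ by small smooth functions of either sign on each set $\{y:c\le\rho_i(\cdot,y)\le R-c\}$. Hence $Y_i=0$.

{\em Step 3: The basic identity.}
Drop the index $i$. Put
\[
 e=\frac{\rho^3}{6z^2}+\eps\beta(\rho) ,\qquad \Pi=\rho e_\rho-e ,\qquad
 H^\eps=\rho\alpha^2-2e+u\rho=H-2\eps\beta .
\]
Note that $e_z=-P$. In this step $z_x$ and $z_y$ are total derivatives. They satisfy $|z_x|\le C_R$. Let $\mathsf d=\del_y-\alpha\del_x$. The relation $\rho_y=(\rho\alpha)_x$ gives $\int\rho\,\mathsf df=0$ and $\mathsf d\rho=\rho\alpha_x$. Also $\rho(e_\rho)_x=\Pi_x-Pz_x$. Consider
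\[
 I=\int\big(e_\rho-\tfrac12\alpha^2-u\big)H^\eps_x+\alpha H^\eps_y
  =-\int H^\eps\big[\mathsf d\alpha+(e_\rho)_x-u_x\big] .
\]
One of the nine products on the right is $\int\rho uu_x$, and another is $-\int\rho\alpha^2\mathsf d\alpha=0$. The remaining seven are
\begin{align*}
 \int\rho\alpha^2u_x-u\rho\,\mathsf d\alpha&=\int\rho\alpha u_y=\int\rho\,\AA u ,\\
 -\int u\rho(e_\rho)_x+2eu_x&=\int uPz_x+\eps(\rho\beta'-3\beta)u_x ,\\
 -\int\rho\alpha^2(e_\rho)_x&=\int2\Pi\alpha\alpha_x+P\alpha^2z_x ,\\
 2\int e\,\mathsf d\alpha&=-2\int\rho\alpha\,\mathsf d(e/\rho)
      =\int2P\alpha(z_y-\alpha z_x)-2\Pi\alpha\alpha_x ,\\
 2\int e(e_\rho)_x&=-\int\tfrac15P\vr^2z_x+2\eps\int\beta'\big(Pz_x-z^{-2}\rho^2\rho_x\big) .
\end{align*}
The function $\rho^2\beta'$ has a primitive bounded by $C_R\beta$. After one more integration by parts we get
\begin{equation}\label{identity}
\begin{aligned}
 I={}&\int\rho(uu_x+\AA u)-\int\big(J^xz_x+J^yz_y\big)\\
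 &+\eps\int\beta'(\rho)\,(\rho u_x+2Pz_x)+O_R\Big(\eps\int\beta\Big) .
\end{aligned}
\end{equation}
Where $\rho_i\le R-1$, the third integrand is $O_R(\beta)$. Where $\rho_i>R-1$, we have $\beta'>0$ and $\rho_k\le\rho_i+1$. There \eqref{hyp} gives $z_{i,x}\ge cR-C$, so the third integrand is positive if $R$ is large.

{\em Step 4: Conclusion.}
The function $\Phi^{\eps,R}$ is Lipschitz, and its derivative equals $(\del_t\FF_t)(h(t))$ almost everywhere. Add $\sum_i\int Y_iH_i^\eps=0$ to this expression. Then \eqref{KZK}, \eqref{visc}, and \eqref{identity} give
\[
 \frac{d}{dt}\Phi^{\eps,R}\ge\RR-\VV-C_R\,\eps\sum_i\int\beta(\rho_i) .
\]
Choose $R$ large and then $\eps$ small, and use \eqref{barrier}. \qed

\subsection{Constant Weights}
Let $W(\psi)=\sqrt{1+\psi^2}-1$.

\begin{Lem}\label{L-entropy}
{\rm(i)} Let $k\in\HH_\xi$ be smooth, let $\Lambda>0$, and set
\[
 \Phi(t;k,\Lambda)=\min_{h\in\HH_\xi}\int L(\nabla h)-uh_x+\Lambda W(h-k) .
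\]
Then $\Phi+Ct$ is nondecreasing, where $C$ depends only on $k$, $\Lambda$, and a bound for $\|u(0)\|_2$.

{\rm(ii)} For smooth $\varphi(X)$ and $t_1\le t_2$,
\begin{equation}\label{entropy}
 \Big[\EE_\xi(u+\varphi)\Big]_{t_1}^{t_2}
 \le\int_{t_1}^{t_2}\!\!\int\vr\,(\varphi_t-\DD\varphi)-H\varphi_x .
\end{equation}
Here $(\vr,\vr\alpha)$ is the gradient of the minimizer for $\EE_\xi(u+\varphi)$ and $H=\vr(\alpha^2-\frac13\vr^2+u)$. In particular, $\EE_\xi(u(t))$ is nonincreasing.
\end{Lem}

\noindent{\bf Proof.}
Apply Lemma \ref{L-master} to one component with $z=1+\gamma\arctan\tilde h$, and let $\gamma,\eps_0\to0$. By \eqref{self} the weight contributes at least $-C\gamma$ to $\RR-\VV$.

For (i) take $G=\Lambda W(h-k)$, and note that $\int|H|\le C$.

For (ii) take $G=\varphi_x\tilde h-b\varphi+W_0(\tilde h)$. Here $W_0\ge0$ is smooth and convex, vanishes on a large interval, and has large slope at infinity. At $\gamma=0$ the minimum is $L(\xi)-\EE_\xi(u+\varphi)$, and $W_0$ vanishes with all its derivatives on every minimizer. The convergence of minimizing sequences noted after \eqref{E} lets us pass to the limit in \eqref{master}. \qed

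\section{Effective Integrands}

\subsection{Fixed Time}
Let $U_n\rightharpoonup U$ in $L^2(\T^2)$, and put $L_n(p)=L(p)-U_n\vr$. The notation $h_n\to h$ will mean uniform convergence within one class $\HH_\xi$, with bounded action.

Let $\sigma(x,y,\xi)$ be measurable in $(x,y)$ and convex in $\xi=(b,m)\in\Xi$, and set $\sigma(0)=0$. We call $\sigma$ an {\em effective integrand} for $(U_n)$ if it has the following three properties.
\begin{itemize}
\item[(a)] Let $h_n\to h$ and $h_n'\to h'$. Let continuous functions $\lambda_n,\lambda_n'$ converge uniformly to positive limits $\lambda,\lambda'$. Then every weak-$*$ limit of $L_n(\lambda_n\nabla h_n+\lambda_n'\nabla h_n')$ is at least $\sigma(\lambda\nabla h+\lambda'\nabla h')$.
\item[(b)] For smooth $h$ and $z$ with $h_x>0$ and $z>0$, there exist $h_n\to h$ with $\int zL_n(\nabla h_n/z)\to\int z\sigma(\nabla h/z)$.
\item[(c)] For some $\omega_0\in L^1$ one has $\sigma\ge-\omega_0$ and $0\le L(\xi)-Ub-\sigma\le\omega_0/b$.
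\end{itemize}

\begin{Lem}\label{L-Gamma}
Some subsequence of $(U_n)$ has an effective integrand.
\end{Lem}

\noindent{\bf Proof.}
For $\xi$ in a compact subset of $\Xi$, small $\vt>0$, and $|e|\le2\vt^2$, convexity gives
\begin{equation}\label{mix}
 L_n\big((1-\vt)(p+e)+\vt\xi\big)\le(1-\vt)L_n(p)+C\vt(1+|U_n|) .
\end{equation}
Also $L_n\ge\frac12L-C|U_n|^{3/2}$, and $|U_n|^{3/2}$ is uniformly integrable.

Pass to a subsequence along which $\int L_n(\nabla h)$ has a $\Gamma$-limit at $l_\xi$ for each rational $\xi$. Let $g_n^\xi\to l_\xi$ be a recovery sequence. This means that no sequence converging to $l_\xi$ has a smaller lower limit of $\int L_n$. We may assume that $L_n(\nabla g_n^\xi)$ converges weak-$*$ to a measure $\mu_\xi$, and that $|U_n|\rightharpoonup V$.

Let $h_n\to h$, with $L_n(\nabla h_n)\rightharpoonup\mu$ along a subsequence. Let $S$ be a compact subset of a small disc, and suppose that $h-l_\xi$ is $\vt^2$-Lipschitz on $S$. We claim that
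\begin{equation}\label{local}
 \mu_\xi(S)\le(1-\vt)\mu(S)+C\vt\int_S(1+V) .
\end{equation}
Let $w$ be a $\vt^2$-Lipschitz extension of $(h-l_\xi)|_S$ plus $c\operatorname{dist}(\cdot,S)$, where $0<c<\vt^2$. The sets $\{w=h-l_\xi\}\setminus S$ are disjoint for different $c$. We can therefore make this set null for the weak-$*$ limits of $1+|U_n|^{3/2}+L(\nabla h_n)+L(\nabla g^\xi_n)$. Let $\phi\ge0$ be a smooth cutoff equal to one on the disc. Take the median
\[
 k_n=\operatorname{med}\big(g_n^\xi-r\phi,\ \ (1-\vt)(h_n-w)+\vt l_\xi,\ \ g_n^\xi+r\phi\big) ,
\]
and extend $k_n-l_\xi$ periodically.

For large $n$ the median is the middle entry near $S$. It is an outer entry outside a closed set that decreases to $S$, up to a null set, as $r\to0$. Compare $g_n^\xi$ with $(1-\vt')k_n+\vt'l_\xi$. Apply \eqref{mix} with $\vt'$ to the outer entries and with $\vt$ to the middle one. Letting $n\to\infty$, $r\to0$, and $\vt'\to0$, in this order, proves \eqref{local}.

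Taking $h_n=l_\xi$ gives $\mu_\xi\le L(\xi)-Ub$. So $\mu_\xi$ has a density, which we call $\sigma(\xi)$. By \eqref{cubic},
\[
 L_n(p)\ge L(\xi)-U_nb+L'(\xi)\cdot(p-\xi)-U_n^2/b .
\]
Taking $p=\nabla g_n^\xi$ gives the rest of (c). Taking for $h_n$ a convex combination of two recovery sequences shows that $\sigma$ is convex on rational points. It thus extends continuously to $\Xi$.

A Sobolev function agrees with a $C^1$ function off a set of small measure \cite{EG}. Hence $\{|\nabla h-\xi|<\vt^2/2\}$ is covered, up to a null set, by countably many admissible sets $S$. Letting $\xi$ range over the rationals and $\vt\to0$ gives $\mu\ge\sigma(\nabla h)$ where $\nabla h\ne0$. On the set where $\nabla h=0$ we have $\del_xh_n\to0$ in $L^2$, so $\mu\ge0$ there. This proves (a) for constant coefficients. The general case follows by freezing the coefficients on small discs. Indeed, changing them by $\eps$ changes $L$ by at most $C\eps\,(L(\nabla h_n)+L(\nabla h_n'))$.

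For (b) choose a partition of unity $(\chi_k)$ and rational $\xi_k$ with $|\nabla h/z-\xi_k|\le\vt^2$ on the support of $\chi_k$. Put
\[
 h_n=h+(1-\vt)z\sum_k\chi_k\big(g_n^{\xi_k}-l_{\xi_k}\big) .
\]
By \eqref{mix} and convexity, the upper limit of $\int zL_n(\nabla h_n/z)$ is at most $\int z\sum_k\chi_k\sigma(\xi_k)+C\vt$. Let $\vt\to0$ diagonally and use (a). \qed

\subsection{Dependence on Time}
From now on $u_n$ is a sequence of viscous solutions with data bounded in $\H$ and with $\nu_1,\nu_2\to0$. By \eqref{KZK} each Fourier coefficient is uniformly Lipschitz in time. We may therefore assume that $u_n\to u$ in $C([0,T];\hbox{w-}\H)$. We write $L_n(p)=L(p)-u_n\vr$.

\begin{Lem}\label{L-time}
Along one subsequence, $(u_n(t))$ has an effective integrand $\sigma(t,\cdot)$ for every $t\in[0,T]$.
\end{Lem}

\noindent{\bf Proof.}
By Lemma \ref{L-entropy}(i) and the Helly Theorem, we can make $\Phi_n(t;k,\Lambda)$ converge for all $t$, all integers $\Lambda\ge1$, and all $k$ in a countable $C^1$-dense set of smooth functions with $k_x>0$. Fix $t$. If some further subsequence has the effective integrand $\sigma$, then (a) and (b) give
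\begin{equation}\label{MY}
 \lim_{\Lambda\to\infty}\lim_{n\to\infty}\Phi_n(t;k,\Lambda)=\int\sigma(\nabla k) .
\end{equation}
The difference $\tau$ of two such integrands thus satisfies $\int\tau(\nabla k)=0$ for all smooth $k$ with $k_x>0$. By (c) it also satisfies $|\tau|\le\omega_0/b$.

Given a smooth function $b(x,y)>0$ and a constant $\bar b>\max b$, take
\[
 k=\bar bx+my+r^{-1}(\bar b-b)\,w(rx) .
\]
Here $w$ is periodic, $w'\ge-1$, and $w'=-1$ off a small set. Let the integer $r$ tend to infinity, and then shrink the small set. We obtain $\int\tau(b(x,y),m)=0$. Now let $b$ tend to a constant on a given measurable set and to infinity off it. This shows that $\tau=0$.

By Lemma \ref{L-Gamma}, every subsequence therefore has a further subsequence with the same effective integrand. Hence the whole sequence has that integrand. \qed

\medskip
For rational $\xi$ we now let $g_n^\xi(t)$ be the minimizer for $\Phi_n(t;l_\xi,\Lambda_n)$, with $\Lambda_n\to\infty$ slowly. It is measurable in $t$. By \eqref{MY} and (a), along a subsequence,
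\begin{equation}\label{corr}
 g_n^\xi(t)\to l_\xi ,\qquad L_n(\nabla g_n^\xi(t))\rightharpoonup\sigma(t,\cdot,\xi)
 \qquad\hbox{for almost every }t .
\end{equation}
In particular, $\sigma$ has a version that is measurable in $X$.

\subsection{Young Measures}
Pass to a subsequence along which $u_n^2$ converges weak-$*$ on $\overline Q$. Let $\omega$ be the density of the absolutely continuous part of the limit. We may also assume that $u_n$ and the countably many fields $\nabla g_n^\xi$ generate a joint Young measure.

For almost every $X$ this gives a probability space with expectation $\<\cdot\>$ and random variables $\su$ and $p_\xi=(\vr,\vr\alpha)$. Let $D_\sigma$ be defined by the first line of \eqref{D}, with $\sigma$ in place of $L$. Then $\<\su\>=u$ and $\<\su^2\>\le\omega$, while \eqref{corr} and (a) give
\begin{equation}\label{Young}
 \<p_\xi\>=\xi ,\qquad \<L(p_\xi)-\su\vr\>\le\sigma(\xi) ,\qquad
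 \<D(p_\xi,p_{\xi'})\>\le D_\sigma(\xi,\xi') .
\end{equation}
By \eqref{Dbound}, the map $\xi\mapsto p_\xi$ extends continuously from $\Xi$ into $L^3\times L^1$, and \eqref{Young} persists. It follows that $\sigma$ is strictly convex. Using \eqref{cubic} and $\|\vr-b\|_2\le(2b)^{1/4}\|\vr-b\|_3^{3/4}$, we find
\begin{equation}\label{deficit}
 0\le L(\xi)-ub-\sigma(\xi)\le\<\su(\vr-b)\>-\tfrac16\big(\<\vr^3\>-b^3\big)
 \le C\omega^{2/3}b^{1/3} .
\end{equation}
Our goal is to show that the first inequality is an equality.

Write $\xi=(b,bA)$ and $z=1/b$. The function $s(A,z)=z\sigma(\xi)$ is strictly convex. For rational $\xi$ let $\bar P$ be the weak-$*$ limit of $P(\nabla g_n^\xi)$ on $Q$. It is a function, bounded by $2(\sigma+\<\su\vr\>)$. Property (a), applied to $(z/z')\nabla g_n^\xi$, gives
\[
 s(A,z')\le s(A,z)+\tfrac12z^3\big(z'^{-2}-z^{-2}\big)\bar P .
\]
Thus $s$ is also locally semiconcave in $z$. Hence $N=-\del_zs$ exists and is continuous, and $N=\bar P\ge b^3/3$ at rational points.

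For $a\in\R$ let $A(a,z)$ be the maximizer of $aA-s(A,z)$. It is continuous and nondecreasing in $a$, and it takes every real value. We regard all quantities as functions of $(a,z)$ or $(a,b)$ through this map. The maximum is a $C^1$ function with gradient $(A,N)$, so
\begin{equation}\label{static}
 \del_zA=\del_aN\qquad\hbox{in distributions} .
\end{equation}
Moreover $(a,-N)$ is a subgradient of $s$. With $E=s-aA+Nz$ this reads
\begin{equation}\label{Fenchel}
 \sigma(\xi')\ge Eb'+am'-N ,\qquad\hbox{with equality only at }\xi'=\xi .
\end{equation}
By \eqref{deficit} we have $|a-A|\le C\omega^{1/3}$ for bounded $z$. By convexity we also have $|E|+N\le C(1+\omega^{2/3})$ for $\xi$ in compact sets.

Finally, densities with distant slopes are almost uncorrelated. For bounded $b$ and $b'$,
\begin{equation}\label{orth}
 |A-A'|\,\big|\<(\vr-b)(\vr'-b')\>\big|\le C(X) .
\end{equation}
It suffices to check this at rational points. Write $\nabla g_n^\xi=(\vr_n,A\vr_n+\tilde\jmath_n)$. The Jacobian of $(g_n^\xi,g_n^{\xi'})$ is
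\[
 (A'-A)\vr_n\vr_n'+\vr_n\tilde\jmath_n'-\vr_n'\tilde\jmath_n ,
\]
and it converges in distributions to $(A'-A)bb'$. The last two terms are bounded by $CL(\vr_n,\tilde\jmath_n)+CL(\vr_n',\tilde\jmath_n')$. The weak-$*$ limit of $L(\vr_n,\tilde\jmath_n)$ is $\sigma+\<\su\vr\>-\frac12bA^2$. By \eqref{deficit} this is bounded independently of $A$.

\section{Commutation Relations}

Define
\[
 B=2s-2z\<P\>+3z\<\su\vr\> ,\qquad M=\<P\alpha\> .
\]
The function $B$ is continuous. It is the effective value of the flux
\begin{equation}\label{H}
 H=2zL_n(p)-2zP+3zu_n\vr .
\end{equation}

\begin{Thm}\label{T-comm}
For almost every $X$, one has $N=\<P\>$, the function $M$ is finite and continuous, and
\begin{gather}
 \big\<\tfrac15P^2+bP(\alpha-A)^2\big\>\le N^2+N|\<\su\vr\>|+5b^2\omega ,\label{moment}\\
 \del_zB=2\,\del_aM\qquad\hbox{in distributions} .\label{dynamic}
\end{gather}
Moreover, any two states satisfy
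\begin{equation}\label{monotone}
 \min(z_0,z_1)\,\<\Gamma\>\le2\,\Delta M\,\Delta A-\Delta N\,\Delta B .
\end{equation}
\end{Thm}

All three relations come from one inequality. For $i=0,1$ fix rational numbers $\bar A_i$ and $c_i>0$, and put $c_*=\min c_i$. Fix $\kappa\in\{0,1\}$ and $\gamma\in(0,1]$. Fix smooth functions $\eta(\theta)$ and $\zeta(\theta)$ on $\T$ with $|\zeta|\le c_*/16$. At each $X$ consider the loops
\begin{equation}\label{loop}
 a_i=\lambda_i(X)+\eta(\theta) ,\qquad z_i^*=c_i+\zeta(\theta) ,
\end{equation}
where $\lambda_i(X)$ is the least number with $\int_\T A(a_i,z_i^*)\,d\theta=\bar A_i$. Write $\xi_i^*$, $A_i$, $N_i$, and so on for the values along these loops.

\begin{Lem}\label{L-loop}
For almost every $X$ one has $N=\<P\>$ and
\begin{equation}\label{loopineq}
\begin{aligned}
 \int_\T\Big\{&\gamma\sum_i\Big[\big\<\tfrac15z_i^*P_i^2+P_i(\alpha_i-A_i)^2-A_i^2P_i\big\>
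     +N_iB_i-\frac{5\omega}{c_i}\Big]\\
 &+\sum_i\big[2\zeta'M_i+\eta'B_i\big]\\
 &+\kappa\big[\min(z_0^*,z_1^*)\<\Gamma\>-2\Delta M\Delta A+\Delta N\Delta B\big]\Big\}\,d\theta\le0 .
\end{aligned}
\end{equation}
In particular, the moments in \eqref{loopineq} are integrable in $\theta$.
\end{Lem}

We first deduce the theorem. We apply the lemma to a countable dense set of its parameters.

\medskip
\noindent{\bf Proof of Theorem \ref{T-comm}.}
Take two identical components with $\eta=\zeta=\kappa=0$. By \eqref{Young} we have $B\ge A^2-zN+z\<\su\vr\>$. This gives \eqref{moment} at rational points, and hence everywhere by the Fatou Lemma. It follows that $M$ is continuous. Taking $\eta=\zeta=0$, $\kappa=1$, and $\gamma\to0$ gives \eqref{monotone} in the same way.

Now take identical components with $\kappa=0$, and let $\gamma\to0$. We get
\[
 \oint B\,da+2M\,dz\le0
\]
around the loop \eqref{loop} for every rational mean slope $\bar A$. Two shifts $\lambda$ with the same mean slope produce the same states, because $A$ is monotone in $a$. By continuity the inequality therefore holds for every shift. Reversing the loop gives equality. So this continuous form is closed, which is \eqref{dynamic}. \qed

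\medskip
\noindent{\bf Proof of Lemma \ref{L-loop}.}
We build a perturbed action whose near minimizers run around the loops on a small scale $\delta$ in $y$. Its minimum stays bounded, while $\RR$ is of order $1/\delta$. Lemma \ref{L-master} then gives a sign to the leading part of $\RR$.

\subsubsection*{Step 1: The Perturbed Action}
Let $S\subset Q$ be a compact set on which $\omega$ is bounded and which is null for the singular part of the limit of $u_n^2$. It suffices to prove \eqref{loopineq} integrated over every such $S$. Off $S$ we redefine the states by using $\eta=\zeta=0$ in \eqref{loop}. Then $\xi_i^*(X,\theta)$ stays in a compact subset of $\Xi$. Put
\[
 f_i^*=1_S\big[\eta'+\gamma N_i+(-1)^i\kappa(N_0-N_1)\big] .
\]

Choose smooth functions $\chi(X)$, $w_i(X,\theta)$, and $f_i(X,\theta)$, depending on an index $k$, with the following behavior as $k\to\infty$. The function $\chi\in(0,1]$ decreases to $1_S$, and $|f_i|\le C\chi$. Moreover,
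\[
 f_i\to f_i^* ,\qquad \tilde A_i:=\bar A_i+\del_\theta w_i\to A_i
\]
boundedly, for almost every $X$, and uniformly in $\theta$. This is possible because $A_i$ has mean $\bar A_i$.

Let $\tau$ be a smooth odd function with $0<\tau'\le1$ and $|\tau|\le c_*/4$, equal to the identity on $[-c_*/8,c_*/8]$. For integer $1/\delta$ substitute $\theta=y/\delta$. For $h_i\in\HH_{(1,\bar A_i)}$ define
\begin{gather*}
 \bar h_i=x+\bar A_iy+\delta w_i ,\qquad \psi_i=\frac{h_i-\bar h_i}{\delta} ,\qquad
 G=\sum_i\big[f_i\psi_i+\Lambda W(\psi_i)\big] ,\\
 z_i=c_i+\chi\big[\tau(\zeta+\gamma\psi_i)+(-1)^i\kappa\,\tau(\psi_0-\psi_1)\big]+\tau(K\delta\psi_i) .
\end{gather*}
The large constant $\Lambda$ will be independent of $k$, while $K$ will depend on $k$. Hypothesis \eqref{hyp} holds, and $z_i\ge c_i/4$.

Let $h(t)$ be the family given by Lemma \ref{L-master} for $u_n$, with $\eps_0=1/n$. We take the limits $n\to\infty$, $\delta\to0$, and $k\to\infty$ in this order. We write $o(1)$ for quantities that vanish in this iterated limit. Comparison with $\bar h$ gives
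\begin{equation}\label{bounds}
 |\Phi(t)|+\sum_i\int\big(L(p_i)+|\psi_i|\big)\le C
\end{equation}
for small $\delta$, with $C$ independent of $t$, $n$, $\delta$, and $k$. By Lemma \ref{L-equi}, $K\delta\|\psi_i\|_\infty\to0$ as $\delta\to0$, uniformly in $t$ and $n$.

\subsubsection*{Step 2: Identification of the Near Minimizers}
Fix $t$ outside a null set. Take any subsequence in $n$ along which $h_i$ converges uniformly and $z_iL_n(p_i)$ converges weak-$*$. Until \eqref{gap} we let $h_i$, $\psi_i$, and $z_i$ denote the limits, and we put $\bar p_i=\nabla h_i/z_i$.

By (a), the limit of $z_iL_n(p_i)$ is $z_i\sigma(\bar p_i)+\mu_i$ with $\mu_i\ge0$. Apply (b) to $\bar h_i$ and $\bar z_i=c_i+\chi\zeta$. This gives
\begin{equation}\label{compare}
 \sum_i\Big(\|\mu_i\|+\int z_i\sigma(\bar p_i)+f_i\psi_i+\Lambda W(\psi_i)\Big)
 \le\sum_i\int\bar z_i\,\sigma(\nabla\bar h_i/\bar z_i) .
\end{equation}
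By \eqref{Fenchel},
\[
 \BB_i:=z_i\sigma(\bar p_i)-E_i\,\del_xh_i-a_i\,\del_yh_i+N_iz_i\ge0 .
\]
The same expression for $(\bar h_i,\bar z_i)$ has integral $o(1)$, by dominated convergence. We now compare the linear terms of the two expressions.

The functions $E_i$ and $N_i$ are dominated in $L^{3/2}$, and $\lambda_i\in L^3$. The gradient of $h_i-\bar h_i=\delta\psi_i$ is bounded in $L^3\times L^{3/2}$, and $\psi_i$ is bounded in $L^1$. Approximate $E_i(X,\theta)$ and $\lambda_i(X)$ by smooth functions, replace $1_S$ by $\chi$, and integrate by parts. We obtain
\[
 \int E_i\,\del_x(h_i-\bar h_i)+a_i\,\del_y(h_i-\bar h_i)=-\int\chi\eta'\psi_i+o(1) .
\]
Next, $|z_i-\bar z_i|\le C\chi+o(1)$, so the integral of $N_i(z_i-\bar z_i)$ off $S$ is $o(1)$. On $S$ the function $N_i$ is bounded and
\[
 z_i-\bar z_i=\gamma\psi_i+(-1)^i\kappa(\psi_0-\psi_1)+O\big(W(\psi_0)+W(\psi_1)\big)+o(1) .
\]
By the choice of $f_i^*$, the terms of \eqref{compare} that are linear in $\psi$ cancel, up to bounded coefficients that tend to zero in $L^1$. Because $|\psi|\le1+W(\psi)$, all the errors are at most $o(1)+C\sum_i\int W(\psi_i)$, with $C$ independent of $\Lambda$. For large $\Lambda$ we conclude that
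\begin{equation}\label{gap}
 \|\mu_i\|+\int\big(\BB_i+W(\psi_i)\big)=o(1) ,
\end{equation}
uniformly over the chosen subsequences.

By strict convexity, $\bar p_i-\xi_i^*\to0$ in measure. The linear terms of $\BB_i$ are uniformly integrable. Hence the limit measure of $z_iL_n(p_i)$ differs from $s_i$ by $o(1)$ in total variation. We return to the near minimizers and integrate in time, using \eqref{bounds}. This gives
\begin{equation}\label{energy}
 \int_Q\min(1,|\psi_i|)\big(1+L(p_i)\big)=o(1) ,\qquad
 \int_Qf_i\big(z_iL_n(p_i)-s_i\big)=o(1) .
\end{equation}

For rational $\xi$, property (a) and \eqref{corr} show that at the fixed time
\begin{equation}\label{close}
 \hbox{every weak-$*$ limit of }D(p_i,\nabla g_n^\xi)\hbox{ is at most }C\mu_i+D_\sigma(\bar p_i,\xi) .
\end{equation}
Round $\xi_i^*(X,y/\delta)$ to a fine rational grid, and apply \eqref{close} to $\min(1,D)$ on each level set. By \eqref{Dbound}, $p_i$ is then close in measure to the corresponding field $\nabla g_n^\xi$. Let $n\to\infty$, refine the grid, and then let $\delta\to0$ and $k\to\infty$. We obtain
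\begin{equation}\label{twoscale}
 \int_Q\Theta(X,y/\delta,u_n,p_0,p_1)
 =\int_Q\int_\T\big\<\Theta(X,\theta,\su,p_{\xi_0^*},p_{\xi_1^*})\big\>+o(1)
\end{equation}
for every bounded $\Theta$ that is measurable in $X$ and continuous in the other variables.

\subsubsection*{Step 3: The Leading Part of $\RR$}
For fixed $\delta$ and $k$ we have $\VV\to0$ with the viscosities. By \eqref{master} and \eqref{bounds}, it follows that $\delta\int_0^T\RR\,dt\le o(1)$.

Put $\bn_i=(0,1,\tilde A_i)$, $\tau_i'=\tau'(\zeta+\gamma\psi_i)$, and $\tau_{01}'=\tau'(\psi_0-\psi_1)$. After multiplication by $\delta$, the bracket paired with $\bJ_i$ in $\RR$ is
\[
 \chi\tau_i'\big[(0,0,\zeta')+\gamma(\bh_i-\bn_i)\big]
 +(-1)^i\kappa\chi\tau_{01}'\,\Delta(\bh-\bn)+K\delta(\bh_i-\bn_i) ,
\]
up to an error bounded by $C_k(\delta+K\delta^2)$. Choose $K$ much larger than $C_k$. By \eqref{self}, the term with $K$ absorbs the contribution of this error, apart from a term that is $O_k(\delta)$.

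In the term with $\gamma$ we use \eqref{self} and $Pu_n\le\frac15zP^2+5u_n^2/c_i$. The term $\delta G_t$ has integral $o(1)$. By \eqref{energy}, so does $W'(\psi_i)H_i$. Therefore
\begin{equation}\label{leading}
 \int_Q\Big(F+\sum_i\big[F_i+f_iH_i-5\gamma\chi u_n^2/c_i\big]\Big)\le o(1) ,
\end{equation}
where
\begin{align*}
 F_i&=\chi\tau_i'\big\{\gamma\big[\tfrac15z_iP_i^2+P_i(\alpha_i-\tilde A_i)^2-\tilde A_i^2P_i\big]
      +2\zeta'P_i\alpha_i\big\} ,\\
 F&=\kappa\chi\tau_{01}'\big\{-\Delta\bJ\cdot\Delta\bh-2\,\Delta\tilde A\,\Delta(P\alpha)\big\} .
\end{align*}

\subsubsection*{Step 4: Passage to the Limit}
We have $F_i\ge\chi\tau_i'\,(cP_i^2+cP_i\alpha_i^2-C)$. The negative part of $F$ is uniformly integrable. Indeed, on $\{\vr_+>R\}$ the bounds \eqref{Pa} and \eqref{cross} give
\[
 F\ge-C(\vr_+^2+\alpha_+^2)\ge-CL(p_+)/R .
\]
On $\{\vr_+\le R\}$ we have $F\ge-C\sum_i|P_i\alpha_i|$, and this sum is bounded in $L^2$ there.

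The quantities $P\alpha$, $P\alpha^2$, and $\Gamma$ are polynomials in $p$. All the coefficients converge in measure, with $\tau_i',\tau_{01}'\to1$ and $z_i-z_i^*\to0$. By truncation, \eqref{cross}, and \eqref{twoscale}, the lower limits of $\int F_i$ and $\int F$ are thus at least the integrals over $S$ of the corresponding terms of \eqref{loopineq}. Also $\int\chi u_n^2=\int_S\omega+o(1)$.

It remains to treat $f_iH_i$, which is bounded in $L^1$. Inequality \eqref{leading} therefore bounds $\int\chi\tau_i'P_i^2$. We have $\tau_i'=1$ where $|\psi_i|\le c_*/16$. By \eqref{energy}, the integral of $P_i$ over the remaining set is $o(1)$. So $\chi P_i$ does not concentrate, and \eqref{twoscale} applies to $f_iz_iP_i$. It also applies to $f_iz_iu_n\vr_i$, which is bounded in $L^{6/5}$. Now \eqref{H} and \eqref{energy} give
\[
 \int_Qf_iH_i=\int_S\int_\T f_i^*B_i+o(1) .
\]
This proves \eqref{loopineq}.

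Finally, take $\eta=\zeta=0$, so that $\xi_i^*$ is a rational constant. Since $D_\sigma(\bar p_i,\xi_i^*)\le C\BB_i$, we see from \eqref{gap}, \eqref{close}, and \eqref{Dbound} that $\vr_i-\del_xg_n^{\xi_i^*}$ is $o(1)$ in $L^3(Q)$. Hence $\int\chi P_i=\int_SN_i+o(1)$. By the previous paragraph the same integral is $\int_S\<P_i\>+o(1)$. Thus $N=\<P\>$ at rational points, and hence everywhere. \qed

\section{Reduction of the Young Measure}

\begin{Thm}\label{T-rigid}
For almost every $X$ one has $\sigma(X,\xi)=L(\xi)-u(X)\,b$ for all $\xi\in\Xi$.
\end{Thm}

\noindent{\bf Proof.}
Fix $X$, and let constants depend on it. Write $\|P\|=\<P^2\>^{1/2}$, and set
\[
 r=\|P\|/N ,\qquad \mu=3N/b^3 ,\qquad V=M/N-a .
\]
The H\"older inequality $\<\vr^3\>\le\<\vr\>^{3/5}\<\vr^6\>^{2/5}$ gives
\begin{equation}\label{Holder}
 0\le\log\mu\le4\log r\le4(r-1) .
\end{equation}
We will show that $r=1$. Then $\vr=b$ almost surely, and \eqref{deficit} proves the theorem.

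{\em Step 1: A Jacobian inequality.}
By \eqref{Pa}, \eqref{moment}, \eqref{Young}, and \eqref{Fenchel}, we have locally
\[
 |\Delta M|^2+|\Delta N|^2\le C\<D\>\le C\big(\Delta a\,\Delta A-\Delta N\,\Delta z\big) .
\]
Now $A$ is monotone in $a$, and $N$ is strictly increasing in $b$. Integrating this bound along the coordinate directions shows that $M,N\in H^1_{\rm loc}$.

By \eqref{static} and \eqref{dynamic}, the functions $A$ and $B$ are locally $H^1$ in $z$ for almost every $a$. By \eqref{monotone}, so is the $L^2$-valued function $P$. As two densities merge, $\Gamma/(\Delta P)^2\to\frac23$. Where $\vr=0$ the derivative $P_z$ vanishes, because $P\ge0$. Dividing \eqref{monotone} by $(\Delta z)^2$ and using the Fatou Lemma gives, almost everywhere,
\[
 \tfrac23z\|P_z\|^2\le2M_zA_z-N_zB_z=2(M_zN_a-N_zM_a) .
\]
In the variables $(a,b)$ this says that $M_aN_b-M_bN_a\ge\frac13b\|P_b\|^2$. Therefore
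\begin{equation}\label{Jac}
\begin{aligned}
 V_aN_b-V_bN_a&\ge\frac{b}{3N}\|P_b\|^2-N_b\ \ge\ 2\|P_b\|-\frac{3N}{b}-N_b\\
 &=2\big(\|P_b\|-N_b\big)+N\,\del_b\log\mu .
\end{aligned}
\end{equation}
Note that $\|P_b\|\ge\<P_b\>=N_b$.

{\em Step 2: Bounds at the boundary.}
The definition of $A$ gives $s(A,z)-aA\le s(a,z)-a^2$. With \eqref{Young} and \eqref{deficit} this yields
\begin{equation}\label{basic}
 \tfrac12\<\vr(\alpha-a)^2\>+\tfrac12\big(N-\tfrac13b^3\big)\le\<\su(\vr-b)\>\le C(bN)^{1/4} .
\end{equation}
So $b\mapsto N$ maps $(0,\infty)$ onto itself, and we may use $(a,N)$ as coordinates. Fix $N_1$ and consider $N\le N_1$. Uniformly in $a$, the bounds \eqref{basic} and \eqref{moment} give
\begin{equation}\label{small}
 cN^3\le b\le(3N)^{1/3} ,\qquad \log\mu\le C(1+|\log N|) ,\qquad \|P\|\le CN^{1/3} .
\end{equation}

Next, $3N|V|\le\<\vr^5\>^{1/2}\<\vr(\alpha-a)^2\>^{1/2}$ and $\<\vr^5\>\le\<\vr^3\>^{1/3}\<\vr^6\>^{2/3}$. Put $e=N^{-1/6}\<\su(\vr-b)\>^{1/2}$, which is bounded by \eqref{basic}. Then
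\begin{equation}\label{V}
 |V|\le Ce\,r^{2/3}\le C(r-1)+Ce .
\end{equation}
For fixed $N$, the variables $\vr-b$ are bounded in $L^2$. By \eqref{orth}, any weak limit of them as $|a|\to\infty$ is orthogonal to all of them, and hence is zero. Thus $e(a,N)\to0$ as $|a|\to\infty$.

{\em Step 3: Integration.}
Let $\chi(a)=\exp(-|a|/R)$. For small $\eps>0$ put
\[
 g(N)=\min\big(N^{-3/4},\ \eps^{-1/2}N^{-1/4}\big) ,\qquad f(N)=\big(g(N)-g(N_1)\big)_+ .
\]
By \eqref{small}, the integral $\int_0^{N_1}g\,r\,dN$ is bounded uniformly in $a$.

Multiply \eqref{Jac} by $\chi f(N)$, with cutoffs at large $|a|$ and small $N$, and integrate by parts. We then remove the cutoffs. For the term with $\|P_b\|-N_b$ we use monotone convergence, and for the others we use \eqref{small} and \eqref{V}. The result is
\[
 2\iint\chi f\big(\|P_b\|-N_b\big)\,db\,da-\iint\chi\,(Nf)'\log\mu\,dN\,da
 \le\frac1R\iint\chi f\,|V|\,dN\,da .
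\]
Both $\|P\|$ and $N$ vanish as $b\to0$. Hence $\int_0^b(\|P_b\|-N_b)\,db\ge N(r-1)$. By the Fubini Theorem, the first term is thus at least $\iint2\chi N|f'|(r-1)\,dN\,da$.

On $(\eps,N_1)$ we have $2N|f'|=\frac32g$ and $(Nf)'\le\frac14g$, and there we use \eqref{Holder}. On $(0,\eps)$ we have $2N|f'|=\frac12g$ and $(Nf)'\le g$, and there we use \eqref{small}. Together with \eqref{V} this gives
\[
 \Big(\frac12-\frac CR\Big)\iint_{N<N_1}\chi\,g\,(r-1)
 \le\frac CR\iint_{N<N_1}\chi\,N^{-3/4}e+CR\,\eps^{1/4}|\log\eps| .
\]
Let $\eps\to0$ and then $R\to\infty$. The right side tends to zero, because $e$ is bounded and vanishes as $|a|\to\infty$. Hence $r=1$ almost everywhere. By continuity, $\vr=b$ for every state. \qed

\section{Global Weak Solutions}

\subsection{Notion of Weak Solution}
A function $u\in C([0,\infty);\hbox{w-}\H)$ is a {\em weak solution} of \eqref{KZ} if
\begin{equation}\label{weak}
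 \Big[\int u\varphi\Big]_0^t=\int_0^t\!\!\int\big(u\varphi_t-\tfrac12u^2\varphi_x-u\,\AA\varphi\big)
\end{equation}
for all $t$ and all smooth $\varphi$ with mean zero in $x$. Then \eqref{KZ} holds in distributions, with $v=\del_x^{-1}u_y$.

\subsection{Existence Theorem}
Our main result is the following.

\begin{Thm}\label{T-exist}
Let $u^{\rm in}\in\H$. Let $u_n$ be viscous solutions with $u_n(0)\to u^{\rm in}$ in $\H$ and with $\nu_1,\nu_2\to0$. Then $(u_n)$ is relatively compact in $C([0,\infty);\hbox{\rm w-}\H)$, and every limit point $u$ is a global weak solution of \eqref{KZ} with $u(0)=u^{\rm in}$.

For $t_1=0$ and almost every $t_1>0$, and for all $t_2\ge t_1$, the limit satisfies $\|u(t_2)\|_2\le\|u(t_1)\|_2$ and the entropy inequalities \eqref{entropy} with $\DD=0$.
\end{Thm}

\noindent{\bf Proof.}
Compactness was noted in Section 4. We pass to the limit in the entropy inequalities, whose fluxes contain $u$ only linearly. We then recover the equation from them. In this way we do not need to exclude concentrations of $u_n^2$.

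{\em Step 1: The entropy inequalities.}
By Theorem \ref{T-rigid} and property (a), for almost every $t$ we have
\begin{equation}\label{Econv}
 \EE_\xi(u_n(t)+\phi)\to\EE_\xi(u(t)+\phi)\qquad\hbox{for all }\xi\in\Xi,\ \phi\in L^2 .
\end{equation}
Let $h_n$ and $h$ be the corresponding minimizers. By \eqref{Econv}, $h$ is almost minimizing for $u_n+\phi$. Hence $\int D(\nabla h_n,\nabla h)\to0$, and $\del_xh_n\to\del_xh$ in $L^3$. Therefore $(h_n)$ is a minimizing sequence for $u+\phi$, and $L(\nabla h_n)\to L(\nabla h)$ in $L^1$. So the fluxes $H$ converge weakly. Now \eqref{entropy} passes to the limit, with weak lower semicontinuity used at $t_2$.

{\em Step 2: The limit of high density.}
Let $\varphi$ have mean zero in $x$. Put $w=u+\varphi$, and take $\xi=(b,0)$ with $b\to\infty$. Write the minimizer as $h=bx+g/b$, and put $r=g_x\ge-b^2$. Then
\[
 b\,\EE_\xi(w)=\max\int\Big(wr-\Upsilon(r)-\frac{g_y^2}{2b\vr}\Big) ,\qquad
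 \Upsilon(r)=\frac{r^2}2+\frac{r^3}{6b^2}\ge\frac{r^2}3 .
\]
Smooth competitors show that the lower limit is at least $\frac12\|w\|_2^2$. The pointwise maximum of $wr-\Upsilon(r)$ tends to $\frac12w^2$ and is at most $w^2$. Hence $b\,\EE_\xi(w)\to\frac12\|w\|_2^2$, and $wr-\Upsilon(r)\to\frac12w^2$ in $L^1$. Because $\Upsilon\le2(\Upsilon-wr)+3w^2$, it follows that
\begin{equation}\label{high}
 r\to w\ \hbox{ in }L^2 ,\qquad \int\frac{|r|^3}{b^2}+\frac{g_y^2}{b\vr}\to0 .
\end{equation}
Expanding $H$ and using $\int\varphi\varphi_x=0$, we find
\begin{equation}\label{bH}
 \int bH\varphi_x=\int\big[b^2(w-r)-r^2+ur\big]\varphi_x+o(1) .
\end{equation}

To evaluate the first term, vary $h$ in the direction $\phi+C(bx-h)/b$, where $\phi=\pm\varphi$ and $C=1+\|\varphi_x\|_\infty$. This one-sided variation is admissible. Where $\vr>0$, the derivative of $j^2/(2\vr)$ is
\[
 \alpha\phi_y-\tfrac12\alpha^2(\phi_x+C)-\frac{C\vr\alpha^2}{2b}
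 \le\frac jb\,\phi_y+\frac12\Big(1-\frac\vr b\Big)^2\phi_y^2 .
\]
The same upper bound holds where $\vr=0$. Multiply the variational inequality by $b^2$ to get
\[
 0\le\int g_y\phi_y+\frac{r^2\phi_y^2}{2b^2}+\Big(b^2(r-w)+\frac{r^2}2\Big)\phi_x
   -Cr\Big(r-w+\frac{r^2}{2b^2}\Big) .
\]
Here $\int g_y\phi_y=\int r\,\AA\phi$. Using both signs and \eqref{high}, we obtain
\[
 \int b^2(w-r)\varphi_x\to\int\tfrac12w^2\varphi_x+w\,\AA\varphi .
\]
So \eqref{bH} tends to $\int\frac12u^2\varphi_x+u\AA\varphi$. All these quantities are bounded uniformly in $t$. After multiplication by $b$, the entropy inequality therefore tends to
\[
 \Big[\tfrac12\|u+\varphi\|_2^2\Big]_{t_1}^{t_2}
 \le\int_{t_1}^{t_2}\!\!\int(u+\varphi)\varphi_t-\tfrac12u^2\varphi_x-u\,\AA\varphi .
\]
The case $\varphi=0$ is the energy inequality. The terms quadratic in $\varphi$ cancel. Replacing $\varphi$ by $\lambda\varphi$ and letting $\lambda\to\pm\infty$ gives \eqref{weak}. \qed

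\subsection{Strong Convergence}
The Hamiltonian of \eqref{KZ} is $\int\frac16u^3+\frac12v^2$. We now assume that each of its terms is initially bounded:
\begin{equation}\label{Ham}
 \|u_n(0)\|_3+\|\del_x^{-1}\del_yu_n(0)\|_2\le C_0 .
\end{equation}

\begin{Thm}\label{T-strong}
Let $u_n$ be viscous solutions that satisfy \eqref{Ham}, with $\nu_1,\nu_2\to0$. If $u_n\to u$ in $C([0,T];\hbox{\rm w-}\H)$, then $u_n\to u$ in $L^q(Q)$ for every $q<2$.
\end{Thm}

\noindent{\bf Remark.}
The data need not converge strongly. Initial oscillations are damped instantly, as they are for the Burgers equation.

\medskip
The proof uses the fact that each entropy controls the waves in one sector of directions. Choose $\pi\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\pi(\cdot-k)=1$. Let $\Pi_k$ be the Fourier multiplier with symbol $\pi(l_2/l_1-k)$ at the frequency $(l_1,l_2)$. Then $\sum_k\Pi_k$ is the identity on $\H$. Put $e_k(w)=\EE_{(1,k)}(w)$.

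\begin{Lem}\label{L-sector}
For $w\in\H$ and $I\subset\Z$,
\begin{equation}\label{sector}
 \Big\|\sum_{k\in I}\Pi_kw\Big\|_{2/3}
 \le C\Big(\sum_{k\in I}e_k(w)\Big)^{1/2}+C\Big(\sum_{k\in I}e_k(w)^{2/3}\Big)^{3/2} .
\end{equation}
Under \eqref{Ham} one has $e_k(u_n(t))\le C/(1+k^2)$ for all $t$, where $C$ depends only on $C_0$.
\end{Lem}

\noindent{\bf Proof.}
Write $h=x+ky+g$ and $\nabla_kg=(g_x,\,g_y-kg_x)=(r,\tilde\jmath)$. Then
\[
 e_k(w)=\max\int\Big(wr-\frac{r^2}2-\frac{r^3}6-\frac{\tilde\jmath^{\,2}}{2(1+r)}\Big) .
\]
Testing with small multiples of a smooth function $g$ gives
\[
 \int wg_x\le2\sqrt{e_k}\,\|\nabla_kg\|_2+2e_k\|\nabla_kg\|_\infty .
\]
By the Hahn-Banach Theorem, $w_x=\nabla_k\cdot(F_k+G_k)$. Here $\|F_k\|_2\le2\sqrt{e_k}$, and $G_k$ is a measure of mass at most $2e_k$. Hence $\Pi_kw=T_k(F_k+G_k)$, where $T_k$ has the symbol $\pi(l_2/l_1-k)\,(1,\,l_2/l_1-k)$.

The symbol of $T_0$ is smooth and homogeneous of degree zero, so $T_0$ is of weak type $(1,1)$ by Calder\'on-Zygmund theory. Each $T_k$ is conjugate to $T_0$ by a shear of the torus. Thus $\|T_kG_k\|_{2/3}\le Ce_k$. The functions $T_kF_k$ are almost orthogonal in $L^2$. This proves \eqref{sector}.

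If $v=\del_x^{-1}w_y$ and $k\ne0$, then
\[
 \int wr=\frac1k\int(vr-w\tilde\jmath\,)
 \le\int\frac{|vr|}{|k|}+\frac{(1+r)w^2}{2k^2}+\frac{\tilde\jmath^{\,2}}{2(1+r)} .
\]
The Young inequality now gives $e_k(w)\le Ck^{-2}(\|v\|_2^2+\|w\|_2^2+\|w\|_3^3)$. Apply this at $t=0$, and use the monotonicity in Lemma \ref{L-entropy}(ii). \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T-strong}.}
It suffices to argue along the subsequence of Section 4. Take $\phi=-u(t)$ in \eqref{Econv}, whose proof used only the bound on the data. For almost every $t$ we get $e_k(u_n(t)-u(t))\to0$ for every $k$. By \eqref{sector}, each $\Pi_k(u_n(t)-u(t))$ tends to zero in measure.

By Lemma \ref{L-sector}, the tail $\sum_{|k|>K}\Pi_ku_n(t)$ is small in $L^{2/3}$ for large $K$, uniformly in $n$. The tail of $u(t)$ is small in $L^2$. Hence $u_n(t)\to u(t)$ in measure. The uniform $L^2$ bound completes the proof. \qed

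\section{Application to Large-Time Behavior}

The linear part of \eqref{KZK} damps solutions at a rate that vanishes with the viscosity. The nonlinear equation decays uniformly. We derive this from compactness by the scaling argument of Chen and Frid \cite{CF}.

\begin{Thm}\label{T-decay}
Let $C_0>0$ and $1\le q<2$. There is a function $d(t)$, tending to zero as $t\to\infty$, such that $\|u(t)\|_q\le d(t)$ for every viscous solution whose data satisfy \eqref{Ham}, for all $0<\nu_1,\nu_2\le1$. The same bound holds for the weak solutions obtained as limits of such solutions.
\end{Thm}

\noindent{\bf Proof.}
Let $u_n$ be any sequence of such viscous solutions, and let $t_n\to\infty$. Let $\lambda_n$ be the integer part of $t_n$. The functions $u_n(\lambda_nX)$ solve \eqref{KZK} with the viscosities divided by $\lambda_n$. They satisfy \eqref{Ham}, and they converge weakly to zero uniformly in time.

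By Theorem \ref{T-strong} there are times $s_n\le t_n$ with $\|u_n(s_n)\|_{3/2}\to0$. By \eqref{Ebound} and the monotonicity of the entropies, $e_k(u_n(t_n))\to0$ for every $k$. Lemma \ref{L-sector} then gives $u_n(t_n)\to0$ in $L^{2/3}$, and hence in $L^q$. The last assertion follows by weak lower semicontinuity. \qed

\end{document}
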